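\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\P{\mathbb P}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\q{\mathfrak q}
\def\s{\mathfrak s}
\def\e{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[]{Algebraic surfaces whose Malcev Lie algebra has polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq1$ we construct a smooth complex affine surface such that the rank of the $n$-th lower central quotient of its fundamental group is of the order of $n^{d-1}$. We also construct a smooth projective surface, of irregularity $8$, for which this rank is of the order of $n$. In each case the Malcev Lie algebra is identified: it is the completion of a central extension of an explicit twisted current algebra.

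These Lie algebras are not solvable and contain no non-abelian free subalgebra. The alternative `finite dimensional or of exponential growth' thus fails for the nilpotent completions of quasi-projective groups, and of K\"ahler groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex algebraic variety, and let $\Gamma_n$, $n\geq1$, be the lower central series of $\Gamma=\pi_1(X)$. We put
$$\g(X):=\bigoplus_{n\geq1}(\Gamma_n/\Gamma_{n+1})\otimes\C,\qquad \varphi_n(X):=\operatorname{rank}\Gamma_n/\Gamma_{n+1}.$$
These numbers measure the torsionfree nilpotent quotients of $\Gamma$. When the quasi-Albanese map is proper, they depend only on its normalised image (\cite{Ca}, \cite{AC}). We are concerned here with how they can grow.

Two behaviours are familiar. If $X$ dominates a curve of negative Euler characteristic, in which case we say that $X$ is \emph{fibred}, then $\varphi_n$ grows exponentially. If $\Gamma$ is virtually nilpotent, then $\varphi_n=0$ for $n$ large. Examples of class $2$ are in \cite{Ca} and \cite{CT}, and an affine example of class $3$ is in \cite{PR}. The problem of finding non-fibred surfaces with a nontrivial nilpotent tower is raised in \cite{BT}; see \cite{BPS} and \cite{DR} for examples with $\varphi_2\neq0$.

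For restricted classes of quotients of a K\"ahler group there is nothing in between. A solvable quotient is virtually nilpotent unless a finite cover of $X$ is fibred (\cite{De}). The lower central ranks of $\Gamma/\Gamma''$ vanish from some point on unless $X$ is fibred (\cite{AFPRW}). A homomorphism $\g(X)\to\mathfrak{sl}_2$ has abelian image unless $X$ is fibred (\cite{MPPS}). We show that no such alternative holds for $\g(X)$ itself. We know of no earlier example in which $\g(X)$ is infinite dimensional and of subexponential growth.

\medskip

{\bf Current algebras.} Let $V=\bigoplus_{v\in I}V_v$ be a vector space graded by a finite abelian group $I$, and let $\s\subset\End(V)$ be one of the Lie algebras below. Write $\s_\delta$ for its elements sending each $V_v$ to $V_{v+\delta}$. Each variable $t_k$, hence each monomial $f$, is given a \emph{class} $[f]\in I$. We consider the Lie algebra
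$$\m=\bigoplus_{f\neq1}\s_{[f]}\otimes f\ \subset\ \s\otimes\C[t_1,t_2,\dots],$$
graded by the degree of $f$, in two cases.

$\bullet$ \emph{The orthogonal case} $\m=\mathfrak o(d)$. Here $I=(\Z/2)^d$, $V$ is an orthogonal sum of nondegenerate quadratic spaces $V_v$ of dimension $10$, and $\s=\mathfrak{so}(V)$. The classes of $t_1,\dots,t_d$ form the standard basis of $I$.

$\bullet$ \emph{The linear case} $\m=\mathfrak l$. Here $I=\Z/2$, $V$ is the sum of two planes $V_1,V_2$, and $\s=\mathfrak{sl}_4$. There are two variables $t_1,t_2$, both of nonzero class.

\medskip

We write $a_n\asymp b_n$ if $a_n/b_n$ stays between two positive constants for all $n\geq1$.

\begin{theorem}\label{affine}
For every $d\geq1$ there is a smooth affine surface $X$ such that $\g(X)$ is a central extension of $\mathfrak o(d)$. One has $\varphi_n(X)\asymp n^{d-1}$.
\end{theorem}

For $d=1$, the ranks are thus bounded and never zero. Our second result is the compact one.

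\begin{theorem}\label{projective}
There is a smooth projective surface $X$, with $q(X)=8$, such that $\g(X)$ is a central extension of $\mathfrak l$. One has $\varphi_n(X)\asymp n$, and $\varphi_n(X)=8(n+1)$ for $n$ odd.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be one of the surfaces of Theorems \ref{affine} and \ref{projective}.

1. The Malcev Lie algebra of $\pi_1(X)$ is not solvable, and contains no non-abelian free Lie algebra.

2. $X$ is not fibred, but $\pi_1(X)$ has torsionfree nilpotent quotients of every class.

3. If $J\subset\Q[\pi_1(X)]$ is the augmentation ideal, $\dim J^n/J^{n+1}$ grows faster than any polynomial and slower than any exponential. Its generating series is transcendental.
\end{corollary}

We use the following standard facts. Let $K(X)$ be the kernel of the cup product $\wedge^2H^1(X,\C)\to H^2(X,\C)$. Assume that $X$ is projective, or that $H^1(X,\C)$ is spanned by logarithmic derivatives of units. Then $\g(X)$ is the quotient of the free Lie algebra on $H_1(X,\C)$ by the ideal generated by $K(X)^\perp$, and the complex Malcev Lie algebra is its completion (\cite{DGMS}, \cite{M}). Moreover, a nonzero logarithmic form has nonzero cohomology class (\cite{D}, 3.2.13--14).

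Let $\q(\m)$ be the Lie algebra generated by $\m_1$, with the kernel of the bracket $\wedge^2\m_1\to\m_2$ as relations. The Appendix proves:

\begin{proposition}\label{alg}
In both cases, the map $\q(\m)\to\m$ is surjective, with central kernel. In the linear case it is bijective in odd degrees.
\end{proposition}

In particular, $\dim\m_n\leq\dim\q(\m)_n\leq\dim\m_1\cdot\dim\m_{n-1}$ for $n\geq2$. The two theorems are thus reduced to finding $X$ such that:
\begin{equation}\label{goal}
H_1(X,\C)=\C^e\oplus\m_1,\qquad K(X)=K_0 .
\end{equation}
Here $K_0\subset\wedge^2H^1(X,\C)$ is the span of the coefficients of $\Theta\wedge\Theta$, where $\Theta\in H^1(X,\C)\otimes\m_1$ is the tautological element. Indeed, \eqref{goal} gives $\g(X)=\C^e\times\q(\m)$.

Both varieties are Galois covers of rational varieties, and the relation $\Theta\wedge\Theta=0$ expresses the vanishing of traces of $2$-forms. Traces are used to produce elements of $K(X)$ in \cite{BPS}. What is new here is that these relations can be iterated indefinitely, and that $H^1(X)$ and $K(X)$ can be determined exactly, which gives the upper bounds.

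\section{Proof of Theorem \ref{affine}}

We construct a smooth quasi-projective $Y$ satisfying \eqref{goal} with $\m=\mathfrak o(d)$. This is enough: $Y$ is homotopy equivalent to a smooth affine variety (\cite{J}), a general linear surface section of which has the same fundamental group (\cite{GM}, II.5.1).

\subsection{The variety}
Let $N=11$, and let $\mathcal P\cong\C^N$ be the space of monic polynomials of degree $N$. We see $I=\{0,1\}^d$ as the set of vertices of a cube. For $a\in(\C^*)^d$ and $v\in I$, put $c_v:=\sum_kv_ka_k$. Let $Y$ be the variety of triples $(P,a,(\xi_{v,i}))$ such that
$$P(z)-c_v=\prod_{i=1}^N(z-\xi_{v,i})\quad\text{for all }v\in I,$$
and such that no critical value of $P$ is equal to two of the $c_v$. The group $G=\prod_vS_v$, with $S_v\cong\mathfrak S_N$, permutes the roots. The quotient $Y/G$ is an open subset of $\mathcal P\times(\C^*)^d$ whose complement has codimension at least $2$.

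The differential of $(\xi_{v,i})_i\mapsto P$ has as image the multiples of $\gcd(P-c_v,P')$. These are pairwise coprime divisors of $P'$. By the Chinese remainder theorem, $Y\to(\C^*)^d$ is smooth.

Let $F$ be a fibre for which the $c_v$ are distinct. Each component of $F$ maps onto $\mathcal P$. It thus contains a point over $z^N+c_v$, and such a point is fixed by $S_v$. The component is therefore stable under $G$. Hence $F$ and $Y$ are connected.

Let $V_v\subset\C^N$ be the standard representation of $S_v$, with its invariant quadratic form. For $u\neq v$, consider the matrix of forms
$$\omega_{uv}:=\big(d\log(\xi_{u,i}-\xi_{v,j})\big)_{i,j}.$$
Its rows and columns have sum $\gamma_{uv}:=d\log(c_u-c_v)$. Let $x_{uv}$ be its projection to $V_u\otimes V_v=\Hom(V_v,V_u)$. If $uv$ is an edge of the cube, of direction $k$, then $x_{uv}$ is regular on $Y$ and $\gamma_{uv}=\gamma_k:=d\log a_k$.

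Take a general point of $F$ and a critical point $p$ of $P$. The variation $\delta P=P'(z)/(z-p)$ defines a tangent vector $\tau_p$ to $F$, along which every root $\xi$ has derivative $-1/(\xi-p)$. Hence
\begin{equation}\label{tangent}
x_{uv}(\tau_p)=r_u(p)\otimes r_v(p),\qquad r_v(p):=\Big(\frac1{\xi_{v,i}-p}\Big)_i\in V_v .
\end{equation}

\subsection{The first cohomology}

\begin{lemma}\label{H1F}
Let $T$ be a nontrivial irreducible representation of $G$. Then $(H^1(F,\C)\otimes T)^G=0$, unless $T=V_u\otimes V_v$ with $u\neq v$. In this case it is spanned by $x_{uv}$.
\end{lemma}

\begin{proof}
Write $T=\bigotimes T_v$, and let $I'$ be the set of $v$ with $T_v$ nontrivial. Represent an invariant class by a closed $T$-valued form $\theta$, with $\int_{g\gamma}\theta=g\int_\gamma\theta$ for every path $\gamma$.

$\bullet$ {\bf Reduction to periods.} Join a base point $c_*\in\C$ to the $c_v$ by arcs meeting only at $c_*$. Place this star in the line $L=\{z^N+c\}\subset\mathcal P$, and lift it to $F$. Call $y_*$ the centre of the lift and $y_v$ its ends; the stabiliser of $y_v$ is $S_v$. We choose $y_*$ so that each set of roots, which is a regular $N$-gon, is numbered cyclically. Put $p_v:=\int_{y_*}^{y_v}\theta$ and $w_{uv}:=p_v-p_u$.

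We claim that $\theta$ is exact if the $p_v$, $v\in I'$, have a common value $p$. The preimage $\tilde L$ of $L$ retracts onto the union of the translates of the lifted star. On this graph $\theta$ has a primitive, with values $-gp$ at $gy_*$ and $g(p_v-p)$ at $gy_v$. It is well defined, since $p_v-p$ is fixed by $S_v$ for every $v$. So $\theta$ is exact near $\tilde L$.

The branch hypersurface of $F\to\mathcal P$ is finite over the space of polynomials modulo constants. By the Zariski--van Kampen theorem, $\pi_1(F)$ is generated by the loops lying over a general line $\{Q+c\}$. These loops can be taken over a fixed disc $|c|\leq R$. They lie near $\tilde L$ when $Q$ is near $z^N$. This proves the claim.

$\bullet$ {\bf A relation.} Fix $u\neq v$ in $I'$, and put $w:=w_{uv}$. Let $\delta:[0,1]\to\C$ be the arc of the star from $c_u$ to $c_v$. For $0\leq s\leq t\leq1$, consider
$$P_{s,t}(z)=\delta(s)+z^{N-1}(z-\lambda),\qquad -\frac{(N-1)^{N-1}}{N^N}\lambda^N=\delta(t)-\delta(s).$$
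There are $N$ continuous choices of $\lambda$ on this triangle. The critical values of $P_{s,t}$ are $\delta(s)$ and $\delta(t)$. Multiple roots thus occur only for $P-c_u$ on the side $s=0$, and for $P-c_v$ on the side $t=1$. So the triangle lifts to $F$, the side $s=t$ going to the chosen path from $y_u$ to $y_v$.

The lift of the side $s=0$ is fixed by the stabiliser $H_i\subset S_u$ of an index $i$. The lift of the side $t=1$ is fixed by a transposition $(j\,j')\in S_v$. The loop around both critical values rotates the roots, and it is the product of $(j\,j')$ and an $(N-1)$-cycle. Hence $j'=j\pm1$. Multiplying $\lambda$ by $e^{2\pi\sqrt{-1}/N}$ rotates all the roots, and adds $1$ to $i,j,j'$.

Shift the numbering at $v$, and put $\sigma_i:=(i,i+1)\in S_v$. By Stokes' theorem, for each $i\in\Z/N$, $w$ is the sum of a vector fixed by $H_i$ and a vector fixed by $\sigma_i$. As $S_u$ and $S_v$ commute:
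$$(\sigma_i-1)w\ \text{ is fixed by }H_i,\text{ for every }i\in\Z/N.$$

$\bullet$ {\bf Conclusion.} Assume that $w\neq0$. Since $T_v$ is nontrivial, some $(\sigma_i-1)w$ is nonzero. So $T_u$ has a vector fixed by $\mathfrak S_{N-1}$, and $T_u=V_u$. By symmetry $T_v=V_v$.

See $w$ as a map $V_v\to V_u\otimes T'$, where $T'$ is the product of the other factors. The relation says that $w(e_i-e_{i+1})=\bar e_i\otimes b_i$, where $\bar e_i$ is the projection of $e_i$ to $V_u$. Summing over $i$ shows that the $b_i$ are equal. Thus
$$w_{uv}=\Sigma_{uv}\otimes b_{uv},$$
where $\Sigma_{uv}\in V_u\otimes V_v$ has rank $10$ and does not depend on $\theta$.

If $|I'|=1$, then $\theta$ is exact by the claim. If $|I'|=2$, we get the bound $1$ for the dimension, and $x_{uv}\neq0$ by \eqref{tangent}. If $I'$ has a third element $v'$, contract the identity $w_{uv}=w_{uv'}+w_{v'v}$ with any decomposable linear form on $T'$. The right side has rank at most $2$ in $V_u\otimes V_v$, and the left side is a multiple of $\Sigma_{uv}$. Hence $w_{uv}=0$. In this case too, $\theta$ is exact.
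\end{proof}

\begin{lemma}\label{H1Y}
$H^1(Y,\C)$ is the direct sum of the span of the $\gamma_k$ and of the spaces $V_u\otimes V_v$ spanned by the coefficients of the $x_{uv}$, where $uv$ runs through the edges.
\end{lemma}

\begin{proof}
The invariant part is $H^1(Y/G)=H^1((\C^*)^d)$. Over a Zariski open subset $B$ of $(\C^*)^d$, $Y$ is a fibre bundle $Y_B$ with fibre $F$. The kernel of $H^1(Y_B)\to H^1(F)$ is $H^1(B)$, on which $G$ acts trivially. By Lemma \ref{H1F}, the non-invariant part of $H^1(Y_B)\supset H^1(Y)$ is the sum of the pairwise non-isomorphic modules given by the $x_{uv}$.

If $uv$ is not an edge, the hyperplane $c_u=c_v$ meets $(\C^*)^d$. The residue of $x_{uv}$ along a divisor over it is a nonzero multiple of the projection of a permutation matrix. So this module does not occur in $H^1(Y)$.
\end{proof}

\subsection{The cup product}
By Lemma \ref{H1Y}, $H_1(Y,\C)=\C^d\oplus\mathfrak o(d)_1$. The block of $\Theta$ attached to an edge $uv$ of direction $k$ is $(-1)^{u_1+\dots+u_d}x_{uv}t_k$. The space $K_0$ is spanned by the coefficients of the matrix products
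$$x_{uv}\wedge x_{vu}\quad(uv\text{ an edge}),\qquad x_{uv}\wedge x_{vw}+x_{uv'}\wedge x_{v'w}\quad(uvwv'\text{ a square}).$$

\begin{lemma}
$K(Y)=K_0$.
\end{lemma}

\begin{proof}
For $\xi\neq\zeta$, Arnold's identity reads
$$d\log(\xi-\eta)\wedge d\log(\eta-\zeta)=d\log(\xi-\zeta)\wedge\big(d\log(\eta-\zeta)-d\log(\xi-\eta)\big).$$
Sum it over the roots $\eta$ of $P-c_v$. This gives, as forms,
\begin{equation}\label{arnold}
x_{uv}\wedge x_{vu}=0,\qquad x_{uv}\wedge x_{vw}=x_{uw}\wedge(\gamma_{vw}-\gamma_{uv})\quad(u\neq w).
\end{equation}
For the two paths from $u$ to $w$ in a square, the last factors are $\gamma_l-\gamma_k$ and $\gamma_k-\gamma_l$. Hence $K_0\subset K(Y)$.

For the converse, we look at each isotypic component of $\wedge^2H^1(Y)$. Recall that $V_v\otimes V_v=\C\oplus V_v\oplus U_v\oplus\wedge^2V_v$, with four distinct irreducible summands, $U_v$ being attached to the partition $(N-2,2)$. Take two critical points $p\neq p'$, and put $r=r_v(p)$, $s=r_v(p')$. Then $r\otimes s$ has a nonzero component in each of the last three summands:

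-- in $\wedge^2V_v$, because the ratios $\mu_i=r_i/s_i$ are distinct;

-- in $V_v$, because $(r_is_i)_i$ is nonzero and has sum $0$;

-- in $U_v$, because $(r_i-r_j)(s_k-s_l)+(s_i-s_j)(r_k-r_l)$ is a nonzero multiple of $\mu_i\mu_j+\mu_k\mu_l$, which cannot vanish for all distinct $i,j,k,l$.

By \eqref{tangent}, the exterior product of $x_{uv}$ and $x_{u'v'}$, without contraction, takes on $(\tau_p,\tau_{p'})$ the value
$$r_u\otimes r_v\otimes s_{u'}\otimes s_{v'}-s_u\otimes s_v\otimes r_{u'}\otimes r_{v'}.$$
As the cube has no triangle, the isotypic components are the following.

(a) The products of the $\gamma_k$ with each other, and with one $x_{uv}$. They are independent as forms, since $x_{uv}$ is nonzero on $F$.

(b) From one edge $uv$: the type $\wedge^2V_v$, which lies in $K_0$, and the types $V_u\otimes\wedge^2V_v$ and $U_u\otimes\wedge^2V_v$. These two have multiplicity $1$, and are nonzero on $(\tau_p,\tau_{p'})$.

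(c) From a path $uvw$: the types $V_u\otimes Z\otimes V_w$ with $Z=V_v$, $U_v$ or $\wedge^2V_v$. They have multiplicity $1$, and are nonzero on $(\tau_p,\tau_{p'})$. There is also the type $V_u\otimes V_w$, of multiplicity $2$. One copy lies in $K_0$, and the other does not lie in $K(Y)$, by \eqref{arnold}.

(d) From two disjoint edges: a product of four standard representations. The multiplicity is $2$ if the four vertices form a square, and $1$ otherwise. The corresponding values $rrss-ssrr$ and $srrs-rssr$ are linearly independent.

Thus $K(Y)=K_0$.
\end{proof}

This establishes \eqref{goal}, and Theorem \ref{affine}.

\section{Proof of Theorem \ref{projective}}

\subsection{The surface}
Let $\omega=e^{2\pi i/3}$. The binary tetrahedral group $A=SL_2(\mathbb F_3)$ is generated by the two elementary matrices $g_0,g_\infty$. They have order $3$, and their product has order $4$. This defines a surjection $\pi_1(\P^1\setminus\{0,1,\infty\})\to A$.

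Embed $A$ in $SU(2)$, and let $H:=A\times\mu_3\subset U(2)$. Its scalar subgroup is $\mu_6$. Let $V_1,V_2$ be the two standard representations of $H\times H$, and put $G:=(H\times H)/\mu_6$, for the diagonal $\mu_6$.

Choose distinct points $a_1,b_1,a_2,b_2\in\C$, called marked points. Let $C$ be their complement in $\P^1$, and let $U$ be the complement of the diagonal in $C\times C$. The cross-ratios
$$\rho_i(z,w)=\frac{(z-a_i)(w-b_i)}{(z-b_i)(w-a_i)}$$
map $U$ to $\P^1\setminus\{0,1,\infty\}$. Put $q_i(z)=(z-a_i)(z-b_i)$. Then $\rho_i$, together with the cube root of $q_i(z)/q_i(w)$, defines a homomorphism $\pi_1(U\cap\C^2)\to H$. Up to conjugacy, it sends the meridians of
$$z=a_i,\quad w=b_i,\quad z=b_i,\quad w=a_i\qquad\text{to}\qquad \omega g_0,\quad\omega^{-1}g_0,\quad\omega g_\infty,\quad\omega^{-1}g_\infty,$$
and those of the four other lines to $1$. The meridians at infinity go to the same scalar for $i=1,2$. We obtain a surjection $\pi_1(U)\to G$.

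Let $S$ be the blow-up of $\P^1\times\P^1$ at the four points $(p,p)$, $p$ marked. The divisor $S\setminus U$ has normal crossings. Let $X'$ be the normalisation of $S$ in the $G$-cover of $U$; it has quotient singularities. Our surface $X$ is the minimal resolution of $X'$.

\subsection{The holomorphic forms}
For a representation $T$ of $G$, write $H^1(X)_T:=(H^1(X,\C)\otimes T)^G$. This is a subspace of $H^1(\pi_1(U),T)$.

\begin{lemma}\label{upper}
Let $T$ be irreducible. Then $H^1(X)_T=0$, unless $T$ is $\Hom(V_1,V_2)$ or $\Hom(V_2,V_1)$. In these cases its dimension is at most $2$. Moreover, $(H^0(X,K_X)\otimes\End V_i)^G=0$.
\end{lemma}

\begin{proof}
Write $T=T_1\otimes T_2$. Each $T_i$ is the product of a character $\chi_i$ of $H$ and of the trivial, standard or adjoint representation of $A$.

If $T_2$ is trivial, $T$ factors through $A/\{\pm1\}$. The corresponding cover of the $\rho_1$-line has branching orders $(3,3,2)$, so it is rational. As $\C(z,w)=\C(\rho_1,w)$, the corresponding quotient of $X$ is a rational surface. It has no holomorphic $1$-forms or $2$-forms. The same holds if $T_1$ is trivial. This also proves the last assertion.

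If $T$ is a nontrivial character, it extends to $C\times C$ as $\chi\boxtimes\chi^{-1}$, with $\chi\neq1$. Then $H^1(X)_T\subset H^1(C\times C,\chi\boxtimes\chi^{-1})=0$.

We may thus assume that $T_1,T_2$ are nontrivial, and that $\dim T_1\geq2$. Cut $\P^1$ along a circle into two open discs $D_i\ni a_i,b_i$, and take a base point $(z_0,w_0)$ with both coordinates on the circle. Let $Z_i\subset\pi_1(U)$ consist of the loops in which $z$ moves in $D_i\cup\{z_0\}$ and $w$ is fixed. Define $W_i$ by exchanging the roles of $z$ and $w$. These four groups generate $\pi_1(U)$, since $Z_1,Z_2$ generate the group of one fibre of $U\to C$, and $W_1,W_2$ that of the other. The groups $Z_i$ and $W_i$ act on $T$ through $T_i$ only, without invariants.

The groups $Z_1$ and $W_2$ commute, and $H^1(Z_1\times W_2,T)=0$ by the K\"unneth formula. The same holds for $Z_2$ and $W_1$. A class in $H^1(\pi_1(U),T)$ is therefore given by a cocycle $c$ such that
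$$c=0\ \text{ on }Z_1W_2,\qquad c(g)=(g-1)v\ \text{ on }Z_2W_1,$$
and the vector $v\in T$ determines the class.

The loop which rotates both points once along the circle belongs to both $Z_1W_2$ and $Z_2W_1$. So it fixes $v$. It is the product $h_1h_2$ of the boundary loops $h_1\in Z_1$ and $h_2\in W_2$. In a basis $(e_k)$ of $T_2$ diagonalising $h_2$, we thus have $v=\sum v_k\otimes e_k$, where each $v_k$ is zero or an eigenvector of $h_1$.

Write $h_1$ as the product, in some order, of lassos $\lambda,\lambda'\in Z_1$ around $a_1,b_1$. Choose a lasso $\mu\in W_1$ around $b_1$ which is disjoint from $\lambda$, and a lasso $\mu'\in W_1$ around $a_1$ which is disjoint from $\lambda'$. Then $\lambda$ and $\mu$ commute. They have the same image $g$ in the first factor $A$, being the meridians of the two branches of $\rho_1=0$ at $(a_1,b_1)$. Likewise $\lambda'$ and $\mu'$ commute, and have the same image $g'$. The elements $g,g'$ have order $3$ and generate $A$. For some $\alpha,\beta\in\Z/3$ depending on $\chi_1$, the loops $\lambda,\mu,\lambda',\mu'$ act on $T_1$ as
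$$\omega^\alpha g,\quad\omega^{-\beta}g,\quad\omega^\beta g',\quad\omega^{-\alpha}g',$$
where $g,g'$ act through the standard or adjoint representation.

The equality $c(\lambda\mu)=c(\mu\lambda)$ gives $(\lambda-1)(\mu-1)v=0$, and similarly for $\lambda',\mu'$. So each $v_k$ lies in both
$$N:=\ker(\omega^\alpha g-1)(\omega^{-\beta}g-1)\quad\text{and}\quad N':=\ker(\omega^\beta g'-1)(\omega^{-\alpha}g'-1).$$
These spaces are stable under $g$ and $g'$ respectively. They have dimension at most $2$, since the eigenvalues of $g,g'$ are simple.

Assume that $v_k\neq0$. It is an eigenvector of $gg'$, say, so $g'v_k$ is proportional to $g^{-1}v_k$ and lies in $N\cap N'$. It is not proportional to $v_k$, as $T_1$ is irreducible. Hence $N=N'$ is a plane stable under $A$, and $N=T_1$. Thus $\dim T_1=2$, and $\{\omega^{-\alpha},\omega^\beta\}=\{\omega,\omega^2\}$. This means that $T_1$ is $V_1$ or $V_1^*$.

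Since the diagonal $-1$ acts trivially, $\dim T_2=2$. The same argument shows that $T_2$ is $V_2$ or $V_2^*$. Since the diagonal $\mu_3$ acts trivially, $T$ is $V_1\otimes V_2^*$ or its dual. Finally, the fixed space of $h_1h_2$ has dimension at most $2$, because $h_1$ has simple eigenvalues on $T_1$.
\end{proof}

\begin{lemma}
$H^0(X,\Omega^1_X)\cong\Hom(V_1,V_2)\oplus\Hom(V_2,V_1)$.
\end{lemma}

\begin{proof}
Let $T$ be one of these two representations. The bundle $\mathcal E=(\mathcal O_{X'}\otimes T)^G$ on $S$ is the extension of the flat bundle $T$ whose residues $R_D$ have eigenvalues in $[0,1)$. By \cite{EV}, Appendix B,
$$c_1(\mathcal E)=-\sum_D\tr(R_D)D,$$
$$ch_2(\mathcal E)=\frac12\sum_D\tr(R_D^2)D^2+\sum_{\{D,D'\}}\tr(R_DR_{D'})\,D\cdot D',$$
where the last sum is over pairs of distinct components of $S\setminus U$.

These components are the strict transforms $L_p$, $M_p$, $\Delta$ of $z=p$, $w=p$, $z=w$, and the exceptional curves $E_p$. Along $\Delta$, both $\rho_i-1$ vanish simply. Along $E_p$, for $p\in\{a_1,b_1\}$, $\rho_1$ is nonconstant and $\rho_2-1$ vanishes simply; symmetrically for the other pair. We get the following table.
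$$\begin{array}{l|c|c|c}
D&D^2&K_S\cdot D&\text{eigenvalues of }R_D\\ \hline
L_{a_1},L_{b_1},M_{a_2},M_{b_2}&-1&-1&0,0,\frac23,\frac23\\[2pt]
M_{a_1},M_{b_1},L_{a_2},L_{b_2}&-1&-1&0,0,\frac13,\frac13\\[2pt]
E_p&-1&-1&\frac14,\frac14,\frac34,\frac34\\[2pt]
\Delta&-2&0&0,0,\frac12,\frac12
\end{array}$$
Replacing $T$ by $T^*$ exchanges the eigenvalues of the first two rows, which does not affect the result. Thus $c_1(\mathcal E)\cdot K_S=16$, and $\sum\tr(R_D^2)D^2=-\frac{94}9$.

The values of $\tr(R_DR_{D'})$ at the crossings are as follows.

-- At the four points $L_p\cap M_{p'}$ with $p,p'$ in the same pair, the residues have complementary kernels, and the value is $0$.

-- At the eight other points $L_p\cap M_{p'}$, they act on different factors of $T$. The value is $\frac49$ at four of them, and $\frac19$ at the four others.

-- For each $p$, the values at $L_p\cap E_p$ and $M_p\cap E_p$ are $\frac23$ and $\frac13$ in some order, for the same reason.

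-- At $\Delta\cap E_p$ the value is $\frac12(\frac14+\frac34)=\frac12$.

The total is $\frac{74}9$, so $ch_2(\mathcal E)=\frac{74}9-\frac{47}9=3$. By Riemann--Roch,
$$\chi(S,\mathcal E)=4-8+3=-1.$$
So $(H^1(X,\mathcal O_X)\otimes T)^G\neq0$ for both choices of $T$. By conjugation, the same holds for $H^0(X,\Omega^1_X)$. We conclude by Lemma \ref{upper}.
\end{proof}

\subsection{The cup product}
In orthonormal bases, we have two equivariant $2\times2$ matrices of holomorphic $1$-forms: $x=(x_{ap})$ with values in $\Hom(V_2,V_1)$, and $y=(y_{pa})$ with values in $\Hom(V_1,V_2)$. Their coefficients form a basis of $H^0(\Omega^1_X)$. Fix an invariant K\"ahler class, and scale $y$ so that $x$ and $y$ have the same $L^2$ norm. Put
$$\theta=\begin{pmatrix}0&x\\y&0\end{pmatrix},\qquad\Theta=t_1\theta+t_2\theta^*.$$
Then $\Theta$ identifies $H_1(X,\C)$ with $\mathfrak l_1$. We omit the sign $\wedge$ in matrix products.

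\begin{lemma}
$K_0\subset K(X)$.
\end{lemma}

\begin{proof}
The last assertion of Lemma \ref{upper} gives $xy=0$ and $yx=0$. So $\theta\theta=\theta^*\theta^*=0$. It remains to see that $\eta:=\theta\theta^*+\theta^*\theta$ vanishes in cohomology. We use the usual argument for Higgs bundles (\cite{S}).

By Schur's lemma, the degree of $\eta$ is a scalar on each $V_i$, proportional to $\|x\|^2-\|y\|^2=0$. So its coefficients are primitive classes. Also $\tr(\eta^2)=0$, because $\theta\theta=0$ and $\tr(\theta\theta^*\theta\theta^*)=-\tr(\theta^*\theta\theta^*\theta)$. As $i\eta$ is hermitian, the Hodge index theorem shows that all its coefficients are exact.
\end{proof}

The group $\mathbf G:=GL(V_1)\times GL(V_2)$ acts linearly on $H^1(X,\C)$, extending the action of $H\times H$. Each irreducible $\mathbf G$-constituent of $\wedge^2H^1(X,\C)$ is a product of two factors of dimension $1$ or $3$, with central character $(k,-k)$, where $k\in\{0,\pm2\}$. Such representations remain irreducible and pairwise distinct on $H\times H$. Hence $K(X)$, being stable under $G$, is stable under $\mathbf G$.

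\begin{lemma}\label{nopencil}
If $\alpha,\beta$ are independent holomorphic $1$-forms on $X$, then $\alpha\wedge\beta\neq0$.
\end{lemma}

\begin{proof}
Otherwise, by the Castelnuovo--de Franchis theorem, they lie in a maximal isotropic subspace $f^*H^0(B,K_B)$, for a fibration $f:X\to B$ onto a curve of genus at least $2$. There are only countably many such subspaces, since each is determined by a rational subspace of $H^1(X)$. The connected group $\mathbf G$ permutes them, so it preserves each of them.

Thus $G$ acts on $B$, and $f^*H^0(B,K_B)$ contains all the coefficients of $x$, or of $y$. A point of $X$ over $L_{a_1}\cap M_{a_2}$ has stabiliser $(\Z/3)^2$, which acts faithfully on $\Hom(V_1,V_2)$. This group would act faithfully on $B$ with a fixed point. This is impossible, as it is not cyclic.
\end{proof}

\begin{lemma}
$K(X)=K_0$.
\end{lemma}

\begin{proof}
$\bullet$ {\bf Types $(2,0)$ and $(0,2)$.} The $\mathbf G$-module $\wedge^2H^0(\Omega^1_X)$ has no multiplicities. It has five constituents outside $K_0$. Two consist of products of coefficients of $x$, and two of products of coefficients of $y$. The fifth is the tensor product of the traceless parts of $\End V_1$ and $\End V_2$. Each of the five contains a nonzero decomposable element, so none lies in $K(X)$, by Lemma \ref{nopencil}.

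By Schur's lemma there is then a constant $\kappa>0$ such that
\begin{equation}\label{gram}
\int_Xx_{ap}\wedge y_{qb}\wedge\overline{x_{cr}\wedge y_{sd}}=\kappa\,(\delta_{ac}\delta_{bd}-\tfrac12\delta_{ab}\delta_{cd})(\delta_{pr}\delta_{qs}-\tfrac12\delta_{pq}\delta_{rs}).
\end{equation}

$\bullet$ {\bf Type $(1,1)$, $k=\pm2$.} By \eqref{gram}, the pairing between the $x_{ap}\wedge\bar y_{qb}$ and their conjugates is a nonzero multiple of $(1-\frac12\sigma)\otimes(1-\frac12\sigma)$, where $\sigma$ exchanges the two factors of $\C^2\otimes\C^2$. It is nondegenerate, so there is no relation.

$\bullet$ {\bf Type $(1,1)$, $k=0$.} Every constituent has a nonzero vector fixed by the diagonal torus of $\mathbf G$. The space of fixed vectors has as a basis the eight elements
$$X_{ap}:=i\,x_{ap}\wedge\bar x_{ap},\qquad Y_{pa}:=i\,y_{pa}\wedge\bar y_{pa}.$$
It meets $K_0$ in dimension $3$, the relations being
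$$\sum_pX_{ap}=\sum_pY_{pa},\qquad\sum_aX_{ap}=\sum_aY_{pa}.$$
So it is enough to show that these classes span a space of dimension at least $5$ in $H^2(X)$.

We have $X_{ap}^2=Y_{pa}^2=0$, and $X_{ap}\cdot Y_{qb}=\kappa(1-\frac12\delta_{ab})(1-\frac12\delta_{pq})$ by \eqref{gram}. Intersecting the relations with these classes shows that two distinct $X_{ap}$ have product $\frac34\kappa$, and so have two distinct $Y_{pa}$. The four $X_{ap}$ are therefore independent.

Put $u=\sum(-1)^{a+p}X_{ap}$ and $u'=\sum(-1)^{a+p}Y_{pa}$. Then $u^2=u'^2=-3\kappa$, and $(u+3u')\cdot X_{ap}=0$ for all $a,p$. If $u'$ were in the span of the $X_{ap}$, we would get $u=-3u'$, contradicting $u^2=u'^2\neq0$.
\end{proof}

This establishes \eqref{goal}, with $e=0$, and Theorem \ref{projective}.

\section{Consequences and remarks}

{\bf Proof of Corollary \ref{cor}.} 1. Setting all the variables equal to $1$ maps $\g(X)$ onto the simple Lie algebra $\s$. So $\g(X)$ and its completion are not solvable. This completion is a central extension of a subalgebra of $\s\otimes\C[[t_1,t_2,\dots]]$. It satisfies a nontrivial polynomial identity, since $\s$ is finite dimensional. A non-abelian free Lie algebra satisfies none.

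2. A fibred variety has exponentially growing $\varphi_n$. Here $\varphi_n$ is polynomially bounded and never zero.

3. By \cite{Q}, the series is $\prod_n(1-z^n)^{-\varphi_n}$. Its radius of convergence is $1$, and its coefficients are at least the partition numbers. So it is not rational. By Fatou's theorem on integral power series of radius $1$, it is transcendental. \qed

\begin{remark}
For $d=1$, $Y$ is the classical Prouhet--Tarry--Escott variety: the pairs of $N$-tuples whose polynomials differ by a nonzero constant. Its quotient by the translations of $z$ is embedded as a closed subvariety of a torus by the units $\xi_{0,i}-\xi_{1,j}$. Bounded ranks thus occur with a proper quasi-Albanese map, which is the setting of \cite{AC}.
\end{remark}

\begin{remark}
The surface of Theorem \ref{projective} was found by applying Katz's middle convolution (\cite{K}) to rank $2$ local systems on $C$. The local system $V_1\oplus V_2$ comes from a reducible one, and $\Theta$ from its deformations. This interpretation is not used in the proofs.
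\end{remark}

\begin{remark}
Our results concern the nilpotent completion. The groups $\pi_1(X)$ are not nilpotent, so they do not answer the question of \cite{AC} on the class of nilpotent K\"ahler groups. We make no claim on the Tits alternative for the discrete groups, nor on the fibrations of the finite covers of $X$.
\end{remark}

\begin{question}
Can $\varphi_n(X)$ have intermediate growth? When $X$ is projective, can it be bounded and never zero, or have polynomial growth of degree greater than $1$?
\end{question}

\section{Appendix: Quadratic covers of current algebras}

We prove Proposition \ref{alg}. The manipulations are those of Steinberg Lie algebras (\cite{KL}, \cite{BM}), but only the relations of degree $2$ are available.

Choose a basis of $V$ adapted to the \emph{blocks} $V_v$. In the linear case the blocks of indices are $\{1,2\}$ and $\{3,4\}$, and distinct indices are called \emph{independent}. In the orthogonal case each block consists of five hyperbolic pairs $\{i,\bar\imath\}$, with $\e_{\bar\imath}=-\e_i$, and indices are \emph{independent} if they lie in different pairs. For independent indices there are root vectors $E_{ij}$, of weight $\e_i-\e_j$, with $[E_{ij},E_{jk}]=E_{ik}$. In the orthogonal case $E_{ij}=-E_{\bar\jmath\bar\imath}$.

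One has $[\s_{[t]},\s_\delta]=\s_{[t]+\delta}$ for each variable $t$, so $\q:=\q(\m)$ maps onto $\m$. The algebra $\q$ is graded by monomials. The algebra $\s_0$, which contains the diagonal Cartan subalgebra, acts on it by derivations. We shall prove:

\medskip
\emph{The map $\q\to\m$ is injective on every weight space of nonzero weight.}
\medskip

This implies the proposition. The kernel is an ideal of weight zero, and $\q_1$ has only nonzero weights, so the kernel is central. In the linear case, the weight zero does not occur in odd degree.

The assertion is clear in degrees $1$ and $2$. Let $n\geq3$, and assume it in degrees less than $n$. For $\deg f<n$, let $e_{ij}(f)$ be the lift of $E_{ij}\otimes f$, and put $e_{ij}(1)=E_{ij}\in\s_0$. This notation presupposes that the blocks of $i,j$ differ by $[f]$. Any identity of nonzero weight and degree less than $n$ which holds in $\m$ holds in $\q$. We now work in $\q_n=[\q_1,\q_{n-1}]$. For $j$ independent of $i$ and $k$, and $f,g\neq1$, put
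$$B_j(f,g):=[e_{ij}(f),e_{jk}(g)].$$

$\bullet$ {\bf Weights which are not roots.} A nonzero such weight space is spanned by brackets $[e_{ij}(t),e_{kl}(g)]$, with $t$ a variable. Suppose that there is an index $p$ independent of $i,j,k,l$, and a factorisation $e_{kl}(g)=[e_{kp}(g'),e_{pl}(g'')]$ with $g',g''\neq1$. Then $e_{ij}(t)$ commutes with both factors, by induction, unless the total weight is of the form $\pm2\e_m$.

Such a factorisation always exists in the orthogonal case. In the linear case it exists if $i,j,k,l$ are not all distinct: take for $p$ a missing index, and use $\deg g\geq2$.

$\bullet$ {\bf Weights which are roots.} The weight space of $\e_i-\e_k$ is spanned by the $B_j(f,g)$, and by the brackets of $e_{ik}(t)$ with elements $h_{pq}(f,g):=[e_{pq}(f),e_{qp}(g)]$ of degree $n-1$. If $\e_p-\e_q\neq\pm(\e_i-\e_k)$, the Jacobi identity expresses the latter brackets in terms of the $B_j$.

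To eliminate $h_{ik}$, take $p$ in the block of $i$ and $q$ in the block of $k$, with $i,p,k,q$ independent. From $e_{ik}(f)=[E_{ip},e_{pk}(f)]$ we get
$$h_{ik}(f,g)-h_{pk}(f,g)=[E_{ip},e_{pi}(fg)]=h_{iq}(f,g)-h_{pq}(f,g).$$
So the $B_j(f,g)$ span. It remains to show that they depend only on the product $fg$, and to treat the weights left over above.

$\bullet$ {\bf The orthogonal case.} We allow $k=\bar\imath$. For $p$ independent of $i,j,k$, and $f,g,h\neq1$, expanding $e_{jk}(gh)=[e_{jp}(g),e_{pk}(h)]$ gives
$$B_j(f,gh)=B_p(fg,h).$$
Every $B_j(f,g)$ with $fg=m$ is thus equal to some $B_{j'}(t,m/t)$, with $t$ a variable. Two such elements are both equal to $B_p(f_2,m/f_2)$, for $f_2$ a suitable divisor of $m$ of degree $2$. An index $p$ independent of the four others exists, as each block has five pairs. So $B_j(f,g)$ depends only on $fg$.

For $k=\bar\imath$ we also have $B_j(f,g)=-B_{\bar\jmath}(g,f)$. These elements therefore vanish. They span the weight space of $2\e_i$, and this case is complete.

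$\bullet$ {\bf The linear case.} We call a monomial even or odd according to its degree. We use the following observation.

\medskip
$(*)$ Let $\Phi(f,g)$ be defined on pairs of odd monomials of total degree $n\geq4$. If $\Phi(fh,g)=\Phi(f,hg)$ for all even $h$, then $\Phi(f,g)$ depends only on $fg$.
\medskip

Indeed, we can reduce to the case where $f$ is a variable. For variables $s,t,t'$ and $g$ odd, $\Phi(s,tt'g)=\Phi(stt',g)=\Phi(t,st'g)$.

Let $i,j,k,l$ be distinct and $f\neq1$. Factor $e_{kl}(gh)$ through $i$, or through $j$, and use the vanishing already proved. This gives:
\begin{align}
[e_{ij}(f),e_{kl}(gh)]&=-[e_{kj}(fg),e_{il}(h)]&&\text{if }h\neq1,\label{one}\\
[e_{ij}(f),e_{kl}(gh)]&=[e_{kj}(g),e_{il}(fh)]&&\text{if }g\neq1.\label{two}
\end{align}
Up to renumbering, two weights which are not roots remain, and $n\geq4$ is then even.

The first is that of $\Phi(f,g):=[e_{13}(f),e_{24}(g)]$. By \eqref{one}, $[e_{23}(f),e_{14}(g)]=-\Phi(f,g)$, and $\Phi$ satisfies the hypothesis of $(*)$. So $\Phi$ is symmetric. By \eqref{two} with $h=1$, it is antisymmetric. Hence $\Phi=0$.

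The second is that of $\Psi(f,g):=[e_{13}(f),e_{42}(g)]$. Put $\Psi'(h,h'):=[e_{12}(h),e_{43}(h')]$. For $f,g$ odd and $h\neq1$ even, \eqref{one} and \eqref{two} give
$$\Psi(f,gh)=\Psi'(h,fg)=-\Psi'(fg,h).$$
In particular $\Psi(f,gh)=\Psi(g,fh)$, so that $\Psi(t,m/t)$ does not depend on the variable $t$ dividing $m$. Then $\Psi'(h,h')$ depends only on $hh'$. Being antisymmetric, it vanishes. So does $\Psi(t,m/t)$.

Finally, consider a root $\e_i-\e_k$, and let $j,l$ be the two other indices. The weights which are not roots being now excluded, we have for $f,h\neq1$:
$$B_j(fg,h)=B_l(f,gh).$$
If $n$ is even, $g$ is even. Taking $g=1$ gives $B_j=B_l$, and $(*)$ applies. If $n$ is odd, take $j$ in the block of $i$. Then $f,g,h$ are odd, and every bracket with product $m$ is equal to some $B_l(t,m/t)$. For variables $s,t$ we have $B_l(s,th)=B_j(st,h)=B_l(t,sh)$. In both cases the brackets depend only on the product, which completes the proof. \qed

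\end{document}
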